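# Uniform stability and convergence of over-relaxed lattice Boltzmann schemes for systems of two conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that lattice Boltzmann schemes converge, up to subsequences and through shocks, to entropy solutions of genuinely non-linear $2\times2$ systems of Smoller–Johnson type. This class contains the isentropic and isothermal Euler equations and the shallow water equations. The initial datum is any bounded measurable function close to a constant. The scheme is only assumed to be consistent and to have a dissipative linearization at that constant. No monotonicity, kinetic entropy or invariant region is needed, and the relaxation parameters may be fixed arbitrarily close to $2$. The main result is an $L^\infty$ bound, uniform in time and in the mesh size, which for gas dynamics includes a lower bound on the density.

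## 1. Introduction

We study the Cauchy problem for a *system of two conservation laws*,
$$
\partial_tU+\partial_x\varphi(U)=0,\qquad U(0,\cdot)=U^\circ\in L^\infty(\mathbb R;\mathbb R^2). \tag{1.1}
$$
The flux is smooth near a state $\bar U$. The matrix $\varphi'(\bar U)$ has distinct real eigenvalues, with left and right eigenvectors $\ell_i,r_i$. We assume the condition of Smoller and Johnson [22]: at $\bar U$,
$$
\big(\ell_i\,\varphi''(r_1,r_1)\big)\big(\ell_i\,\varphi''(r_2,r_2)\big)>0,\qquad i=1,2. \tag{1.2}
$$
It implies genuine non-linearity. For a barotropic gas, $\varphi(\varrho,m)=(m,m^2/\varrho+p(\varrho))$ and $\varphi''(r_j,r_j)=(0,p''+2p'/\varrho)$ for both $j$. Thus (1.2) holds for every law $p=\varrho^\gamma$ with $\gamma\ge1$.

### 1.1. State of the art

The available convergence proofs for lattice Boltzmann schemes with shocks concern scalar equations and rest on monotonicity [7, 1, 2]. Aregba-Driollet and Bellotti [2] treat two-relaxation-times (TRT) schemes. They leave three questions open: relaxations with negative coefficients, general non-linear equilibria, and systems.

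For systems, vectorial schemes go back to Graille [15]. Entropy stability is known when suitable kinetic entropies exist [16, 5], and limiters can enforce positivity [25]. The recent paper [26] still presents non-linear stability and convergence for systems as a challenge.

For other discretizations, DiPerna's theorem [12] gives compactness once an $L^\infty$ bound and entropy estimates are known. The bound is usually obtained from invariant regions, as for the Lax–Friedrichs scheme [11] and relaxation schemes [17]. Over-relaxation does not preserve these regions in general. For gas dynamics they also contain the vacuum. Total variation is not a safe substitute, since it can grow even for Godunov's scheme [3]. Glimm and Lax [14], and later Bianchini, Colombo and Monti [6], constructed small solutions from small $L^\infty$ data. Their proofs use wave interaction estimates that we do not have for a lattice scheme.

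### 1.2. The interest of dispensing with invariant regions

We prove the following (Theorems 6.1 and 6.2).

> Suppose that the linearization of a consistent lattice Boltzmann scheme at $\bar U$ is dissipative. If $\|U^\circ-\bar U\|_{L^\infty}$ is small, the numerical solution stays close to $\bar U$ for all times and all mesh sizes. Along subsequences it converges strongly to an entropy solution of (1.1).

This addresses the three questions of [2] together, for small data in one dimension. To our knowledge it is the first convergence theorem for lattice Boltzmann schemes applied to a non-linear system with shocks.

The proof bounds two Riemann invariants $w,z$, which for a gas both increase with the density. The upper bounds come from testing the scheme against an adjoint diffusion, as in Evans [13]. The errors caused by non-monotonicity are absorbed by the dissipation of Fisher information, a computation going back to McKean [19].

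The lower bound is harder, because shocks of one family decrease the other invariant. We select a point and a scale at which $w+z$ is almost minimal. A shock in the past of this point would have still lower values in front of it. The past is therefore almost constant, and too little is lost there to produce the minimum. This part adapts Dafermos' backward characteristics [9]. It also uses the idea, known for scalar laws [10], that few entropies suffice to force one-sided estimates.

### 1.3. Plan of the work

Section 2 defines the schemes. Section 3 derives a modified equation whose remainders are controlled across shocks. Sections 4 and 5 prove the upper and lower bounds. Section 6 deduces stability and convergence, and Section 7 lists what remains open.

## 2. Multiple-relaxation-times lattice Boltzmann schemes

### 2.1. Parameters

- The steps satisfy $\Delta t=\Delta x/\lambda$ with $\lambda>0$ fixed. We put $F=\varphi/\lambda$ and call $\lambda_1<\lambda_2$ the eigenvalues of $F'$.
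- The unknown is $f_j^n\in\mathbb R^q$. Its components have integer velocities $c_1,\dots,c_q$, not necessarily distinct, and $\mathsf C=\operatorname{diag}(c_i)$.
- The conserved moments are $U=\mathsf Pf$, where $\mathsf P$ is a $2\times q$ matrix.
- The equilibrium is any smooth map with $\mathsf Pf^{\rm eq}(U)=U$ and $\mathsf{PC}f^{\rm eq}(U)=F(U)$.
- The relaxation matrix is a linear map $\mathsf S:\ker\mathsf P\to\ker\mathsf P$. BGK schemes have $\mathsf S=\omega I$. TRT schemes multiply the even and odd parts in the velocity by $\omega_s$ and $\omega_a$.

### 2.2. Algorithm

We set $f_j^0=f^{\rm eq}(U_j^0)$, where $U_j^0$ is the cell average of $U^\circ$. Relaxation and transport read
$$
f_j^{n,\star}=f_j^n+\mathsf S\big(f^{\rm eq}(U_j^n)-f_j^n\big),\qquad f_{i,j}^{n+1}=f_{i,j-c_i}^{n,\star}. \tag{2.1}
$$

### 2.3. Parameters ensuring dissipation

The amplification matrix and the numerical viscosity are
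$$
\hat{\mathsf G}(\xi)=e^{-i\xi\mathsf C}\big(I+\mathsf S(f^{\rm eq\,\prime}(\bar U)\mathsf P-I)\big),\qquad B=\mathsf{PC}\big(\mathsf S^{-1}-\tfrac12\big)\big(\mathsf Cf^{\rm eq\,\prime}-f^{\rm eq\,\prime}F'\big).
$$
Let $b_i=\ell_iBr_i$, with $\ell_ir_i=1$.

**Definition 2.1 (Dissipative scheme).** The scheme is *dissipative* if:

- (a) $I-\mathsf S$ has spectral radius less than $1$;
- (b) $\hat{\mathsf G}(\xi)$ has spectral radius less than $1$ for $0<|\xi|\le\pi$;
- (c) $b_1,b_2>0$ at $\bar U$.

Condition (c) is the one of Majda and Pego [18]. The next criterion uses the stability structure of [4].

**Proposition 2.2 (Sufficient condition).** Let $\mathcal K$ be the range of $f^{\rm eq\,\prime}(\bar U)$. Suppose that, for some inner product, $\mathsf C$ is symmetric, $\mathcal K\perp\ker\mathsf P$, and $\mathsf S$ is symmetric with spectrum in $(0,2)$. Suppose also that the complexification of $\mathcal K$ contains no eigenvector of $e^{-i\xi\mathsf C}$ for $0<|\xi|\le\pi$. Then the scheme is dissipative.

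*Proof.* Condition (a) is clear. Transport is unitary, and the linearized relaxation fixes $\mathcal K$ and strictly shortens every other vector. This gives (b).

The vectors $k_j=f^{\rm eq\,\prime}r_j$ are eigenvectors of the compression of $\mathsf C$ to $\mathcal K$, so they are orthogonal. The vector $y_j=(\mathsf C-\lambda_j)k_j\in\ker\mathsf P$ is non-zero, and $b_j|k_j|^2=(y_j,(\mathsf S^{-1}-\frac12)y_j)>0$. ∎

**Remark 2.3 (Examples).**

1. The vectorial version of the $\mathrm D_1\mathrm Q_3$ scheme of [2] has $f_0^{\rm eq}=(1-2\mathscr L)U$ and $f_\pm^{\rm eq}=\mathscr LU\pm F(U)/2$. Its linearization splits into two scalar schemes with weights $1-2\mathscr L$ and $\mathscr L\pm\lambda_j/2$. Take the inner product given by the inverse weights. The BGK scheme is then dissipative for *every* $\omega\in(0,2)$ when $\max|\lambda_j|<2\mathscr L<1$.
2. The same argument applies to the scalar TRT schemes at $\lambda_j=0$, and dissipativity persists for small $\lambda_j$. So every $(\omega_s,\omega_a)\in(0,2)^2$ is allowed for $\lambda$ large.
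3. For a gas near rest, take $\lambda=1$ and velocities $0,\pm1,\pm2$, with even weights $\pi_i>0$ of sum $1$ and second moment $c^2=p'(\bar\varrho)$. Put
$$
f_i^{\rm eq}=\pi_i\Big[\varrho+\frac{c_im}{c^2}+\frac{c_i^2-c^2}{\sum_l\pi_lc_l^4-c^4}\Big(\frac{m^2}\varrho+p(\varrho)-c^2\varrho\Big)\Big].
$$
Then $\mathcal K=\{\pi_i(\alpha+\beta c_i)\}$, and its non-zero elements have at most one vanishing component. This $\mathrm D_1\mathrm Q_5$ scheme is dissipative for all $(\omega_s,\omega_a)\in(0,2)^2$.

## 3. Modified equation and entropy balances

### 3.1. Further assumptions and conventions

From now on (1.2) holds and the scheme is dissipative. We fix a smooth entropy $H$ with $H''(\bar U)>0$. The flux of an entropy $\eta$, relative to $F$, is denoted by $\psi_\eta$. We normalize $\bar U=0$ and $f^{\rm eq}(0)=0$, and make $H$, $H'$ and $\psi_H$ vanish at $0$. Until Section 6 we use lattice units, $\Delta x=\Delta t=1$.

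Choose Riemann coordinates $(w,z)$ vanishing at $0$, with $r_1=\partial_wU$, $r_2=\partial_zU$ and $-\partial_w\lambda_1(0)=\partial_z\lambda_2(0)=1$. Distances between states are measured in the maximum norm of $(w,z)$. Differentiating $z'F'=\lambda_2z'$ and using (1.2) gives
$$
z''(r_1,r_2)=\frac{\partial_w\lambda_2}{\lambda_2-\lambda_1},\qquad z''(r_1,r_1)=\frac{z'F''(r_1,r_1)}{\lambda_2-\lambda_1}>0. \tag{3.1}
$$
The reflection $x\mapsto-x$ exchanges $w$ and $z$. We prove statements for one family and use them for both.

Constants $C,c>0$ depend only on the flux, the scheme, $H$, and the number of derivatives taken. We choose $M$ small, then $T_0$ large, then a small bound $\delta$ on $\|U^\circ\|_{L^\infty}$. Put
$$
t_0=M^{-1},\qquad N=\lceil\log(1/M)\rceil,\qquad \epsilon=N^{-1/2}.
$$
One step of (2.1) is Lipschitz, so we may assume $|f^n|\le M^5$ for $n\le2T_0$. Sections 3–5 work under the **induction hypothesis**
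$$
|f_j^n|\le M\quad\text{for all }j\text{ and all }n<n_0,\qquad\text{where }n_0\ge T_0. \tag{3.2}
$$
Then $|f^n|\le CM$ for any fixed number of further steps, which provides the margin needed for differences and mollification. All estimates concern the strip $t_0\le t\le n_0$.

### 3.2. Smoothing

Write the scheme as $f^{n+1}=\mathsf Gf^n+\mathsf T\mathcal N(f^n)$. Here $\mathsf G$ is the linearized step, $\mathsf T$ is transport, and $\mathcal N(f)=O(|f|^2)$ takes values in $\ker\mathsf P$. The symbol $\nabla$ denotes a forward difference in space or time. The next lemma is a matrix form of Thomée's estimates [24].

**Lemma 3.1 (Linear kernels).** The kernel of $\mathsf G^n$ is bounded in $\ell^1$. The kernels of $\nabla_x\mathsf G^n$, $\mathsf G^{n+1}-\mathsf G^n$ and $\mathsf G^n\mathsf T|_{\ker\mathsf P}$ have $\ell^1$ norm at most $C(1+n)^{-1/2}$.

*Proof.* At $\xi=0$ the eigenvalue $1$ is semisimple and double. The reduced $2\times2$ matrix is $I-i\xi F'(0)+O(\xi^2)$. Since $\lambda_1\ne\lambda_2$, its eigenvalues $\mu_j$ and the projectors $\Pi_j$ are analytic, and $\Pi_j(0)$ vanishes on $\ker\mathsf P$. Second-order perturbation gives $\mu_j=\exp(-i\lambda_j\xi-b_j\xi^2+O(\xi^3))$.

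With a cut-off $\chi$ near $0$, we have $\hat{\mathsf G}^n=\chi\sum_j\mu_j^n\Pi_j$ up to a term exponentially small in $C^1$. It remains to treat multipliers $a=\chi\mu_j^n\xi^m\tilde a$ with $\tilde a$ smooth. The exponent is $m=0$ for the first kernel and $m=1$ for the others. After translation by an integer nearest to $n\lambda_j$,
$$
\|a\|_{L^2}\le Cn^{-1/4-m/2},\qquad\|a\|_{H^1}\le Cn^{1/4-m/2}.
$$
By Carlson's inequality, the $\ell^1$ norm of the kernel is at most $C\|a\|_{L^2}^{1/2}\|a\|_{H^1}^{1/2}$. ∎

Let $g=|\nabla_xf|+|\nabla_tf|$, extended by zero for $n<0$ and beyond the margin after $n_0$.

**Lemma 3.2 (Differences).** We have $|\nabla^jf|\le CM^{j+1}$ for $j\le4$. Moreover $|\nabla^2f|\le C\epsilon\,\nu*g$ for $n>N$, where $\nu$ is a probability measure on $\mathbb Z^2$ supported in $\{|y|\le CN\}$.

*Proof.* We argue by induction on $j$. With $S_j=\sup|\nabla^jf|$, the discrete chain rule gives $|\nabla^j\mathcal N|\le C(MS_j+M^{j+2})$. Use Duhamel's formula over $L\approx cM^{-2}$ steps:
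$$
\nabla^jf^n=\mathsf G^L\nabla^jf^{n-L}+\sum_{i<L}\mathsf G^i\mathsf T\,\nabla^j\mathcal N(f^{n-1-i}).
$$
In the first term, move one difference onto $\mathsf G^L$, using the scheme if it is a time difference. Since $|f^n|\le M^5$ at early times, Lemma 3.1 gives
$$
S_j\le CL^{-1/2}M^j+CL^{1/2}(MS_j+M^{j+2}).
$$
This proves the first claim for $c$ small.

For the second, write the formula for $\nabla f$ over $N$ steps and take one more difference. The result is bounded by $g$ convolved with a non-negative kernel of mass $C(N^{-1/2}+MN)\le C\epsilon$. ∎

Extend lattice functions as piecewise constant functions of $(t,x)$. Let $\phi$ be a $C_c^\infty$ probability density convolved four times with the indicator of the unit square. Derivatives of $\phi*f$ of order at most four are then smooth local averages of the corresponding differences. With $\kappa(y)=c(1+|y|)^{-8}$ of mass one on $\mathbb R^2$, define
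$$
\bar f=\phi*f,\qquad V=\mathsf P\bar f,\qquad D=(\kappa+\kappa*\nu)*\phi*g^2.
$$
From now on $w,z,\lambda_i,b_i$ are evaluated at $V$. The function $D$ plays the role of the dissipation density. It satisfies
$$
g^2+\nu*g^2\le CD\le CM^4,\qquad D(Q+y)\le(1+|y|)^8D(Q). \tag{3.3}
$$
Write $\partial$ for $\partial_t$ or $\partial_x$. Lemma 3.2 gives
$$
|\partial\bar f|\le C\sqrt D,\qquad|\partial^j\bar f|\le C\min\big(\epsilon\sqrt D,\,M^{1+\min(j,4)}\big)\quad(j\ge2). \tag{3.4}
$$

### 3.3. Modified equation

We use two classes of smooth remainders.

- $W\in\mathcal W$ if $W=AV_x+O(\epsilon\sqrt D)$ for a constant matrix $A$, and $|\partial^jW|\le C\min(\epsilon\sqrt D,M^{2+\min(j,3)})$ for $j\ge1$.
- $E\in\mathcal Q$ if $|\partial^jE|\le CD$ for $j\ge0$, and $|\partial^jE|\le CM^5$ for $j\ge2$.

By (3.3) and (3.4), both classes are stable under differentiation, multiplication by smooth functions of $V$, and convolution with compactly supported measures. Also $\mathcal W\cdot\mathcal W\subset\mathcal Q\subset\mathcal W$. The symbols $\partial^2\mathcal W$ and $\partial\mathcal Q$ denote finite sums of such derivatives.

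**Proposition 3.3 (Modified equation).** We have $f=f^{\rm eq}(V)+O(\sqrt D)$, $\partial V\in\mathcal W$, and
$$
V_t+F(V)_x\in(B(V)V_x)_x+\partial^2\mathcal W+\partial\mathcal Q. \tag{3.5}
$$
There is a smooth vector field $G$ such that
$$
D\le C|V_x|^2+\operatorname{div}_{t,x}G,\qquad|G|\le\epsilon D^{3/4}. \tag{3.6}
$$

*Proof.* Put $\bar f^{\rm eq}=\phi*f^{\rm eq}(U)$ and $E=\bar f^{\rm eq}-f^{\rm eq}(V)$. We first check that $E\in\mathcal Q$. Subtracting an affine function from $f^{\rm eq}$ does not change $E$. Subtracting the tangent at a nearby value of $U$ gives $|\partial^jE|\le CD$. Subtracting the tangent at $0$ gives $|\partial^jE|\le CM^5$ for $j\ge3$. For $j=2$, both terms of $\partial^2E$ equal $f^{\rm eq\,\prime}\partial^2V+f^{\rm eq\,\prime\prime}(\partial V,\partial V)+O(M^5)$.

Let $(\mathsf Dh)_i=h_i(t+1,x+c_i)-h_i(t,x)$ and $\mathsf d=\partial_t+\mathsf C\partial_x$. By Taylor's formula, $\mathsf D-\mathsf d-\frac12\mathsf d^2$ consists of local averages of third derivatives. Extend $\mathsf S^{-1}$ to a matrix $\Lambda$ with range in $\ker\mathsf P$. The mollified scheme reads
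$$
\mathsf{PD}\bar f=0,\qquad\bar f=\bar f^{\rm eq}-\Lambda\mathsf D\bar f.
$$
These identities give $f=f^{\rm eq}(V)+O(\sqrt D)$. Up to $O(\epsilon\sqrt D)$, they also give $\partial\bar f=f^{\rm eq\,\prime}\partial V$ and $V_t=-F'V_x$. Hence $\partial V,\partial\bar f\in\mathcal W$.

Substitute the second identity twice into the first. With $Z=V_t+F(V)_x$, we obtain
$$
Z\in\mathsf{Pd}\big(\Lambda-\tfrac12\big)\mathsf df^{\rm eq}(V)+\partial^2\mathcal W+\partial\mathcal Q.
$$
In particular $Z\in\partial\mathcal W$. Now
$$
\mathsf df^{\rm eq}(V)=(\mathsf Cf^{\rm eq\,\prime}-f^{\rm eq\,\prime}F')V_x+f^{\rm eq\,\prime}Z.
$$
The first term lies in $\ker\mathsf P$ and produces $(BV_x)_x$. The second lies in $\partial\mathcal W+\mathcal Q$. This proves (3.5).

First differences near a point equal $\partial\bar f+O(\epsilon\sqrt D)$, so $\phi*g^2\le C|V_x|^2+C\epsilon^2D$. The field
$$
\Gamma(y)=-y\int_1^\infty(\kappa+\kappa*\nu)(\tau y)\,\tau\,d\tau
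$$
has divergence $\kappa+\kappa*\nu-2\delta_0$ and satisfies $|\Gamma|\le CN^8|y|^{-1}(1+|y|)^{-6}$. Therefore $D=2\phi*g^2+\operatorname{div}(\Gamma*\phi*g^2)$. Hölder's inequality and (3.3) give $|\Gamma*\phi*g^2|\le CN^8MD^{3/4}$, and (3.6) follows. ∎

### 3.4. Entropy balances

**Proposition 3.4 (Corrected entropies).** For every smooth entropy $\eta$ there are smooth functions $\hat\eta=\eta(V)+O(\sqrt D)$ and $\hat\psi_\eta=\psi_\eta(V)+O(\sqrt D)$ with
$$
\partial_t\hat\eta+\partial_x\hat\psi_\eta=-m_\eta,\qquad|m_\eta|\le CD.
$$
If $\eta$ is affine, then $m_\eta=0$. If $\eta''\ge c>0$ and $M$ is small, then $m_\eta\ge cD$. The constants are uniform over bounded families of entropies.

*Proof.* Multiply (3.5) by $\eta'(V)$, and put the divergence terms into $\hat\eta$ and $\hat\psi_\eta$. This leaves $m_\eta=\eta''(V_x,BV_x)+O(\epsilon D)$, and leaves nothing if $\eta$ is affine. Since $\eta''(r_1,r_2)=0$,
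$$
m_\eta=b_1\eta''(r_1,r_1)w_x^2+b_2\eta''(r_2,r_2)z_x^2+C'w_xz_x+O(\epsilon D)
$$
with a constant $C'$. The cross term is removed by a compensating function in the manner of [21]:
$$
(\lambda_2-\lambda_1)(0)\,w_xz_x=\partial_t(wz_x)-\partial_x(wz_t)+O(\epsilon D).
$$
In the convex case we conclude with (3.6). ∎

Write $\mu(A)=\iint_AD$. Since $\hat H$ and $\hat\psi_H$ are $O(M^2)$, every square of side $r$, intersected with the strip, satisfies
$$
\mu(\text{square})\le CM^2r. \tag{3.7}
$$
For a Lipschitz curve $X(t)$, put $\mathcal F_\eta[X]=(\hat\eta\dot X-\hat\psi_\eta)(t,X(t))$. Between two curves we have
$$
\frac d{dt}\int_X^Y\hat\eta\,dx=\mathcal F_\eta[Y]-\mathcal F_\eta[X]-\int_X^Ym_\eta\,dx. \tag{3.8}
$$

## 4. Upper bounds and backward characteristics

Let $\mathcal L=\partial_t+\lambda_2\partial_x-\partial_xb_2\partial_x$ and $b_{21}=z'Br_1$. By (3.5),
$$
\mathcal Lz\in(b_{21}w_x)_x-z''(V_x,BV_x)+z'(V)\,(\partial^2\mathcal W+\partial\mathcal Q). \tag{4.1}
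$$

**Lemma 4.1 (One-sided gradient bounds).** We have $z_x\le CM^{5/2}$ and $w_x\ge-CM^{5/2}$.

*Proof.* Freeze the coefficients outside $\mathcal L$ at $0$ and work up to $O(M^5)$. Then (3.5) and (4.1) give
$$
\mathcal Lz_x+z_x^2+\partial_w\lambda_2\,w_xz_x=b_{21}w_{xxx},\quad\mathcal L(wz_x)=(\lambda_2-\lambda_1)w_xz_x,\quad\mathcal Lw_{xx}=(\lambda_2-\lambda_1)w_{xxx}.
$$
So $y=z_x+(\partial_w\lambda_2\,wz_x-b_{21}w_{xx})/(\lambda_2-\lambda_1)$ equals $z_x+O(M^3)$ and satisfies $\mathcal Ly+y^2\le CM^5$. Since $y=O(M^5)$ at $t_0$, the maximum principle gives $y\le CM^{5/2}$. ∎

Call an expression *negligible* if it has the form $\mathcal L\Phi+\partial_x^2G_2+\partial_xG_1+G_0$, where
$$
|\Phi|\le CM^2,\qquad|G_2|\le C\epsilon D^{1/2},\qquad|G_1|\le C\epsilon D^{3/4},\qquad|G_0|\le C\epsilon D.
$$
We write $\equiv$ for equality up to negligible terms.

**Lemma 4.2 (Normal form).** We have $z_x^2\equiv0$, and $\operatorname{div}G\equiv0$ for the field in (3.6). There are constants $\gamma_0>0$ and $C_1,C_2$ such that
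$$
\mathcal Lz\equiv-\gamma_0w_x^2+C_1w_xz_x+C_2z_{xxx}.
$$

*Proof.* Let $a=a(V)$ be smooth. Replace time derivatives using $\partial_t=\mathcal L-\lambda_2\partial_x+\partial_xb_2\partial_x$, and move coefficients through derivatives by Leibniz' rule and (3.4). This shows that $\operatorname{div}G$ and $a\,\partial\mathcal Q$ are negligible. So is $a\,\partial^2R$, whenever $R$ and its derivatives are $O(\epsilon\sqrt D)$.

In particular $0\equiv\mathcal Lw_{xx}\equiv(\lambda_2-\lambda_1)(0)w_{xxx}$. Since $V_t\in\mathcal W$, every element of $a(\partial^2\mathcal W+\partial\mathcal Q)$ is thus congruent to a constant multiple of $a(0)z_{xxx}$.

Next expand the negligible term $\mathcal L\big(aw_x/(\lambda_2-\lambda_1)\big)$, using $w_t+\lambda_1w_x\in\partial\mathcal W+\mathcal Q$. With constants $C',C''$, the result is
$$
(aw_x)_x\equiv\frac{a\,\partial_w\lambda_2}{\lambda_2-\lambda_1}w_x^2+\partial_za\,w_xz_x+a(0)\big(C'w_xz_x+C''z_{xxx}\big). \tag{4.2}
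$$
Taking $a=zb_{21}$ gives $z(b_{21}w_x)_x\equiv0$, hence $z\mathcal Lz\equiv0$ by (4.1). From $\mathcal L(z^2)=2z\mathcal Lz-2b_2z_x^2$ we get $z_x^2\equiv0$.

Finally take $a=b_{21}$ and insert (4.2) into (4.1). The coefficient of $w_x^2$ is
$$
\frac{b_{21}\partial_w\lambda_2}{\lambda_2-\lambda_1}-b_{21}z''(r_1,r_2)-b_1z''(r_1,r_1).
$$
By (3.1) the first two terms cancel, and the sum is negative. ∎

For a Lipschitz curve $X$ on $[t_0,t_Q]$, put $e=\dot X-\lambda_2(V(t,X))$. Let $\bar z_X(s)$ be the mean of $z(t,X(t))$ over $[t_Q-s,t_Q]$. All such windows are understood to lie in the strip.

**Definition 4.3 (Characteristics and scales).** The curve $X$ is a *2-characteristic from* $Q=(t_Q,x_Q)$ if its cost
$$
M^2|X(t_Q)-x_Q|+\int_{t_0}^{t_Q}\big(e^4+D(t,X)\big)\,dt
$$
is at most $2M^{8/9}$. We define 1-characteristics and $\bar w_X$ in the same way. A *scale* is a number $2^is_*$ with $i\in\mathbb N$ and $s_*=M^{-10/3}$.

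**Proposition 4.4 (Upper bound and existence of characteristics).** For every point $Q$ of the strip, $z(Q)\le CM^{4/3}$. Among the 2-characteristics from $Q$ of cost at most $M^{8/9}$:

- (a) for each $T$, there is one with $\bar z_X(T)\ge z(Q)-CM^{10/9}$;
- (b) there is one with $\bar z_X(s_*)\le z(Q)+CM^{10/9}$.

*Proof.* Solve the adjoint equation
$$
\rho_t+(\lambda_2\rho)_x+(b_2\rho_x)_x=0
$$
backward from $t_Q$. The terminal datum is the probability density proportional to $\operatorname{sech}(M^{2/3}(x-x_Q))$. The ratio of $\rho$ to this datum solves a linear parabolic equation with bounded smooth coefficients. So it is bounded above and below and has bounded derivatives, which justifies the integrations by parts below.

Put $u=\rho_x/\rho$. Using $\rho(2u_x+u^2)_x=2(\rho u_x)_x$, we find
$$
\frac d{dt}\int\rho u^2=2\int\rho u_x\big((\lambda_2)_x+(b_2)_xu+b_2u_x\big).
$$
Also $\int\rho u^4=-3\int\rho u^2u_x$, so $\int\rho u^4\le9\int\rho u_x^2$. Let double integrals run over $[t,t_Q]\times\mathbb R$. Young's inequality gives
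$$
\mathcal I:=\iint\rho\,(D+u_x^2+u^4)\le C\iint\rho D+CM^{4/3}.
$$

We have $\frac d{dt}\int\rho\Phi=\int\rho\mathcal L\Phi$ and $\rho_{xx}=\rho(u_x+u^2)$. Hence every negligible $R$ satisfies $|\iint\rho R|\le C(M^2+\epsilon\mathcal I)$. This applies to $z_x^2$ and $\operatorname{div}G$. With $\mathcal A(t)=\iint\rho w_x^2$, (3.6) therefore gives
$$
\mathcal I\le C(\mathcal A+M^{4/3}).
$$
By Cauchy–Schwarz, $\iint\rho w_xz_x$ and $\iint\rho z_{xxx}=\iint\rho_{xx}z_x$ are $O(\sqrt\epsilon\,(\mathcal I+M^{4/3}))$. Moreover $\int\rho z=z(Q)+O(M^{4/3})$ at time $t_Q$. Lemma 4.2 now yields
$$
\int\rho z\,(t,x)\,dx-z(Q)=\big(\gamma_0+O(\sqrt\epsilon)\big)\mathcal A(t)+O(M^{4/3}). \tag{4.3}
$$
At $t=t_0$ this proves the upper bound. It also shows $\mathcal A\le CM$, hence $\mathcal I\le CM$.

Lemma 4.1 gives $w_x^2\le CM^2(w_x+CM^{5/2})$. Since $\mathcal Lw=(\lambda_2-\lambda_1)(0)w_x+O(M^3)$, we obtain
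$$
\mathcal A(t_Q-s_*)\le C(M^3+M^{9/2}s_*)\le CM^{7/6}. \tag{4.4}
$$

The flow $\dot X=\lambda_2+b_2u$ transports $\rho$. Choose $X(t_Q)$ at random with density $\rho(t_Q)$. The expected cost is at most $CM$, so the cost exceeds $M^{8/9}$ with probability at most $CM^{1/9}$. Conditioning on the complementary event changes the expectation of $\bar z_X$ by $O(M^{10/9})$. Claims (a) and (b) follow from (4.3) and (4.4). ∎

## 5. The lower bound

Put $\mathcal E(s)=Ms^{2/3}$. For $s\ge s_*$, on any time interval of length $O(s)$, a characteristic satisfies
$$
\int(e^2+\sqrt D)\,dt\le CM^{4/9}s^{1/2}\le C\mathcal E(s). \tag{5.1}
$$

### 5.1. Comparison with displaced curves

For $|k|\le CM$ we define two entropies by Goursat problems in the $(w,z)$ plane:
$$
\eta_k(w,k)=0,\qquad\eta_k(0,z)=(z-k)+A_0(z-k)^2,
$$
$$
a_k(w,k)=\exp\Big(-\int_0^w\frac{\partial_w\lambda_2}{\lambda_2-\lambda_1}(w',k)\,dw'\Big),\qquad a_k(0,z)=1.
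$$
By (3.1), $\eta_k$ is uniformly convex near $0$ for a large fixed $A_0$.

For both entropies, $\lambda_2\eta-\psi_\eta$ is constant on $\{z=k\}$, and we normalize it to vanish there. Its $z$-derivative is $\eta\,\partial_z\lambda_2$. With $v=z-k$, the following hold up to factors $1+O(M)$:
$$
\eta_k\simeq v,\qquad\lambda_2\eta_k-\psi_{\eta_k}\simeq\tfrac12v^2,\qquad a_k\simeq1,\qquad\lambda_2a_k-\psi_{a_k}\simeq v. \tag{5.2}
$$

Given a 2-characteristic $X$ and a Lipschitz function $\xi(t)$, define the *displaced curve* $\tilde X$ by $\int_X^{\tilde X}\hat a_k\,dx=\xi$. Tildes denote values on $\tilde X$, and quantities without tildes are taken on $X$. Put $d=|\int_X^{\tilde X}D\,dx|$.

**Lemma 5.1 (Displacement).** Suppose $\dot\xi=-\vartheta v+\beta$, with constants $\vartheta\in[0,1]$ and $\beta$. Then $|\tilde e|\le C(M+|\beta|+|e|+d)$, and
$$
\frac d{dt}\int_X^{\tilde X}\hat\eta_k+\int_X^{\tilde X}m_{\eta_k}+\frac{\tilde v^2}8+\Big(\frac38-(1-\vartheta)^2\Big)v^2\le C\Big(Md+\beta^2+e^2+\sqrt D+\sqrt{\tilde D}\Big). \tag{5.3}
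$$

*Proof.* Formula (3.8) for $a_k$, together with (5.2), gives
$$
\tilde e=\dot\xi+v-\tilde v+O\Big(M(|\dot\xi|+|v|+|\tilde v|)+|e|+\sqrt D+\sqrt{\tilde D}+d\Big).
$$
Consequently
$$
\mathcal F_{\eta_k}[\tilde X]-\mathcal F_{\eta_k}[X]=\tilde v(\dot\xi+v)-\tfrac12\tilde v^2-\tfrac12v^2,
$$
up to $C\big(M(v^2+\tilde v^2)+(|v|+|\tilde v|)|e|\big)$ and the right-hand side of (5.3). Use $(1-\vartheta)v\tilde v\le\frac14\tilde v^2+(1-\vartheta)^2v^2$, and Young's inequality on the other products. ∎

The term $\sqrt{\tilde D}$ is handled by averaging, denoted by $\langle\cdot\rangle$. Consider a family of displaced curves in a square of side $O(s)$. Suppose that at each time $\xi$ is uniformly distributed on an interval of length at least $s^{2/3}$. Then (3.7) and Cauchy–Schwarz give
$$
\Big\langle\int\sqrt{\tilde D}\,dt\Big\rangle\le C\big(s\cdot M^2s/s^{2/3}\big)^{1/2}=C\mathcal E(s). \tag{5.4}
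$$

For $s\ge s_*^{40}$, let $s'$ be the largest scale not exceeding $s^{1/40}$.

**Lemma 5.2 (Monotonicity along characteristics).** Let $X$ be a 2-characteristic from $Q$, and let $s\ge s_*^{40}$. For every scale $T\ge s'$,
$$
|z(Q)-\bar z_X(s')|\le\tfrac14s^{1/6}\sqrt{D(Q)},\qquad\bar z_X(s')\le\bar z_X(T)+s^{-1/240}.
$$

*Proof.* By (3.3) and (3.4), the oscillation of $V$ within distance $Cs'$ of $Q$ is at most $C(s')^5\sqrt{D(Q)}$. This gives the first inequality.

For a scale $r$, take $k=\bar z_X(2r)$ and $\xi(t)=-\int_{t_Q-2r}^tv$. This function vanishes at both ends of the window, and its midpoint value is $r(\bar z_X(r)-\bar z_X(2r))$. Suppose this value is positive, and let $I$ be the component of $\{\xi>0\}$ containing the midpoint.

Apply (5.3) on $I$ to $\xi+y$, and average over $y\in[0,r^{2/3}]$. Since $\tilde X\ge X$, the term $\int m_{\eta_k}\ge cd$ absorbs $CMd$. The end terms are $O(\mathcal E(r))$. By (5.1) and (5.4), $\int_Iv^2\le C\mathcal E(r)$. Cauchy–Schwarz then gives
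$$
\bar z_X(r)-\bar z_X(2r)\le CM^{1/2}r^{-1/6}.
$$
Sum over the scales from $s'$ to $T/2$. ∎

**Lemma 5.3 (Comparison with spatial averages).** Let $X$ be a 2-characteristic from $Q$. Let $T\ge s_*$, $k=\bar z_X(T)$ and $T^{2/3}\le|h|\le T$. Then
$$
\int_{x_Q}^{x_Q+h}\hat\eta_k(t_Q,x)\,dx\le C\Big(\frac{h^2}T+\mu(\mathcal Z)+\mathcal E(T)\Big).
$$
Here $\mathcal Z$ is the set of $(t,x)$ with $t_Q-T\le t\le t_Q$ for which $x-X(t)$ lies within $2\int_t^{t_Q}|v|$ of the segment joining $0$ and $4h$.

*Proof.* Let $\xi_0=\int_{X(t_Q)}^{X(t_Q)+h}\hat a_k\,dx$. Apply (5.3), with $\vartheta=1$ and $\beta=\xi_0/T$, to
$$
\xi(t)=\int_t^{t_Q}v+\xi_0\,\frac{t-t_Q+T}T+y.
$$
Average over $y$ between $0$ and $T^{2/3}\operatorname{sgn}h$. The region between the curves lies in $\mathcal Z$. At time $t_Q-T$ their distance is $O(T^{2/3})$. At time $t_Q$ they are within $O(T^{2/3})$ of $x_Q$ and $x_Q+h$. Conclude with (5.1) and (5.4). ∎

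**Lemma 5.4 (Macroscopic scales).** Let $\theta=M^{1000}$. If $T_0$ is large and $\delta$ is small, every 2-characteristic from $Q$ satisfies $\bar z_X(s)\ge-M^2$ for scales $s\in[\theta t_Q/2,\theta t_Q]$.

*Proof.* The case $t_Q\le T_0$ is trivial. Otherwise write $R=t_Q$ and $\chi=e^{-|x-x_Q|/R}$, and put $E=\int\chi\hat H\,dx$ and $E_1=\int\chi D\,dx$. Then $|E-\int\chi H(V)|\le C\sqrt{RE_1}$. Proposition 3.4 and Young's inequality give
$$
E'+cE_1\le C(E+1)/R.
$$
Below, $o(\cdot)$ refers to $T_0\to\infty$ and $\delta\to0$ with $M$ fixed. At time $t_0$, $V$ and $D$ tend uniformly to $0$ with $\delta$, so $E(t_0)=o(R)$.

By (3.7), some $\tau\in[R-\sqrt R,R]$ has $E_1(\tau)\le C\sqrt R$. Gronwall's lemma gives
$$
\int\chi|V(\tau)|^2dx+\int_{t_0}^\tau E_1\,dt=o(R).
$$
Apply Lemma 5.3 to $X$ restricted to $t\le\tau$, with $T=s$ and $h=M^3s$, and divide by $h$. We get $\eta_k(0)\le CM^3+o(1)$, hence $k\ge-CM^3-o(1)$. Finally $\bar z_X(s)=k+o(1)$. ∎

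### 5.2. Flat cones

Fix a point $P$, a 2-characteristic $X$ and a 1-characteristic $X'$ from $P$, both of cost at most $M^{8/9}$. They bound the backward cone
$$
\Omega_R=\{t_P-R\le t\le t_P,\ X(t)\le x\le X'(t)\},\qquad R\le t_P/2.
$$
A characteristic ends within $2s_*^{1/3}$ of its point, and $\int|e|\le\tau^{3/4}$ over any time $\tau$. So characteristics of different families from the same point separate linearly outside a *tip* of size $O(s_*^{1/3})$. Tips contribute $O(\mathcal E(s_*))$ to the entropy estimates below and $O(s_*^{1/3})$ to displacements. We absorb them without further mention.

Fix $C_0\ge1$ such that $V$ takes its values in a $(w,z)$-square of side $C_0M$, and let $K$ be a state in this square. We call $\Omega_R$ *$(\sigma,s)$-flat* if
$$
|V-K|\le\sigma+s^{1/6}\sqrt D\quad\text{in }\Omega_R.
$$
In that case $|V-K|^2+\sqrt D\le C(\sigma^2+\Theta)$ there, where $\Theta=s^{1/3}D+\sqrt D$.

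**Lemma 5.5 (Dissipation in a flat cone).** Let $T\ge s\ge s_*$ and $Ms^{-1/3}\le\sigma^2$. If $\Omega_{4T}$ is $(\sigma,s)$-flat, then $\mu(\Omega_{2T})\le C\sigma^2T$. Moreover $\int\Theta\,dt\le C\mathcal E(T)$ along any curve of duration $O(T)$ on which $\int D\,dt\le CM^{8/9}$.

*Proof.* The second claim follows as in (5.1). By (3.7), some time in $[t_P-4T,t_P-2T]$ has $\int D\,dx\le CM^2$ across the cone. Integrate the balance of $H(U)-H(K)-H'(K)(U-K)$ over the part of the cone above that time. All boundary terms are $O(\sigma^2T+\mathcal E(T))$. ∎

**Lemma 5.6 (One-sided estimate).** Let $r\ge s\ge s_*^{40}$ and $Ms^{-1/3}\le\sigma^2$, and let $S\ge2r$ be a scale. If $\Omega_{4S}$ is $(\sigma,s)$-flat, then every $Q\in\Omega_r$ satisfies
$$
z(Q)\le\bar z_X(S)+C\Big(\frac rS+\sigma^2+s^{-1/240}\Big)+\tfrac14s^{1/6}\sqrt{D(Q)}.
$$

*Proof.* Take a 2-characteristic from $Q$ of cost at most $M^{8/9}$, and let $Y$ be its pointwise maximum with $X$. Then $Y$ is a 2-characteristic from $Q$, and it lies in $\Omega_{2S}$ for $t\in[t_Q-S,t_Q-r]$.

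Integrate (3.8) over this interval for $a_k$, with $k=z(K)$. As $Y\ge X$ and $\hat a_k>0$, the left-hand side is at most $Cr$. On both curves,
$$
\mathcal F_{a_k}=(a_k\partial_z\lambda_2)(K)\,(z-k)+O(\sigma^2+\Theta+|e|).
$$
By Lemma 5.5 we obtain $\bar z_Y(S)\le\bar z_X(S)+C(r/S+\sigma^2+S^{-1/4})$. Apply Lemma 5.2 to $Y$. ∎

The next estimate is the core of the argument. The loss of $z$ along $X$ over one scale is of higher order than the oscillation inside the cone, whatever happens outside it.

**Proposition 5.7 (Superlinear loss).** Let $s$ be a scale. Assume either (i) $\sigma=C_0M$, or (ii) $s^{-1/300}\le\sigma\le C_0M$. If $s/\sigma\le t_P/2$ and $\Omega_{s/\sigma}$ is $(\sigma,s)$-flat, then
$$
\bar z_X(2s)-\bar z_X(s)\le C\sigma^{31/30}.
$$

*Proof.* In both cases $s^{-1/3}\le\sigma^{10/9}$ and $\mathcal E(s)\le\sigma^{19/9}s$. Choose a scale $T$ comparable to $s\sigma^{-1/15}$, and put $I=[t_P-2s,\ t_P-\sigma^{1/2}s]$.

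*Step 1: a smoothed trace of $w$.* Let $L$ be a large constant, to be fixed in Step 3. Lemma 5.5 gives $\mu(\Omega_{2T})\le C\sigma^2T$. Hence there is $h\in[L\sigma s,2L\sigma s]$ such that
$$
\int_ID(t,X+h)\,dt+\int_I\langle D\rangle\,dt\le C\sigma^{14/15}\le CM^{8/9}.
$$
In Steps 1 and 2, $\langle\cdot\rangle$ is the mean over $x\in[X(t),X(t)+h]$, a segment that lies in the cone. It follows that the integrals over $I$ of $\Theta(X)$, $\Theta(X+h)$ and $\langle\Theta\rangle$ are $O(\sigma^{19/9}s)$.

Consider the affine entropy $\zeta(U)=w'(K)(U-K)$, and set
$$
\mathsf w(t)=w(K)+\langle\hat\zeta\rangle,\qquad\mathsf m(t)=\frac1h\int_0^h\Big(1-\frac yh\Big)\hat\zeta(t,X+y)\,dy.
$$
For $0\le y\le h$ we have $\hat\zeta=w-w(K)+O(\sigma^2+\Theta)$ and
$$
\mathcal F_\zeta[X+y]=(\lambda_2-\lambda_1)(K)\,\hat\zeta+O\big(\sigma^2+\Theta+\Theta(X)+e^2\big).
$$
Also $|\mathcal F_\zeta|\le C(\sigma+\Theta^{1/2}+|e|)$. Since $m_\zeta=0$,
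$$
h\dot{\mathsf w}=\mathcal F_\zeta[X+h]-\mathcal F_\zeta[X],\qquad h\dot{\mathsf m}=\langle\mathcal F_\zeta\rangle-\mathcal F_\zeta[X].
$$
Therefore, with $C$ independent of $L$,
$$
\int_I(\dot{\mathsf w}^2+\dot{\mathsf m}^2)\,dt\le\frac{C\sigma^2s}{h^2}\le\frac C{L^2s}. \tag{5.5}
$$
As $\int_I\mathsf m^2\le C\sigma^2s$, interpolation gives $\sup_I|\mathsf m|\le C\sigma^{1/2}$. Integrating the identity for $\dot{\mathsf m}$ yields
$$
\Big|\int_I\big(w(t,X)-\mathsf w\big)\,dt\Big|\le C_L\sigma^{3/2}s. \tag{5.6}
$$

*Step 2: the trace is close to its smoothed version.* Let $Q$ be a point of $X$ with $t_Q\in I$. There is a 1-characteristic $Y$ from $Q$ with
$$
w(Q)\le\bar w_Y(T)+C\sigma^{10/9}+s^{1/6}\sqrt{D(Q)}.
$$
This is Proposition 4.4(a) in case (i) and Lemma 5.2 in case (ii).

By Lemma 5.5 and (5.1), an $i$-characteristic stays within $C\sigma T$ of a line of speed $\lambda_i(K)$ as long as it remains in $\Omega_{2T}$. This applies to $X$, $X'$ and $Y$. Since $\sigma^{1/2}s\gg\sigma T\gg h$, the curve $Y$ does not reach $X'$ within time $T$. It separates from $X$ by transversality. In particular $|\bar w_Y(T)-w(K)|\le C\sigma$.

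Use the reflection of Lemma 5.3 with a negative displacement, so that the spatial segment lies to the right of $Q$. Its region $\mathcal Z$ extends at most $CM(t_Q-t)$ to the left of $Y$. Apart from the tip, it therefore lies in the tube
$$
\mathcal T_Q=\Omega_{2T}\cap\{|x-x_Q-\lambda_1(K)(t-t_Q)|\le C\sigma T\}.
$$
Expanding the entropy to first order at $K$, the lemma gives
$$
\bar w_Y(T)\le\mathsf w(t_Q)+C\Big(\sigma^2+\langle\Theta\rangle+\frac hT+\frac{\mu(\mathcal T_Q)+\mathcal E(T)}h\Big).
$$
Both $h/T$ and $\mathcal E(T)/h$ are at most $C_L\sigma^{16/15}$. A given point belongs to $\mathcal T_Q$ only for a set of $t_Q$ of measure $O(\sigma T)$. So the mean of $\mu(\mathcal T_Q)/h$ over $I$ is at most $C\sigma^2(T/s)^2\le C\sigma^{28/15}$. The mean of $s^{1/6}\sqrt{D(Q)}$ is at most $Cs^{-1/3}$.

We conclude that $\int_I(w-\mathsf w)_+\le C_L\sigma^{16/15}s$. By (5.6) the same bound holds for $\int_I|w-\mathsf w|$. Flatness gives $|w-\mathsf w|^2\le C(\sigma|w-\mathsf w|+\Theta+\langle\Theta\rangle)$, and so
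$$
\int_I\big(w(t,X)-\mathsf w\big)^2dt\le C_L\sigma^{31/15}s. \tag{5.7}
$$

*Step 3: little is dissipated behind $X$.* Let $k$ be the mean of $z(t,X)$ over $I$, and let $\xi(t)=-\int_{t_P-2s}^tv$. Since $\int(z-z(K))^2\le C\sigma^2s$ over the whole window, $|k-\bar z_X(2s)|\le C\sigma^{5/4}$. Hence
$$
\bar z_X(2s)-\bar z_X(s)=-\xi(t_P-s)/s+O(\sigma^{5/4}).
$$
We may assume $\xi(t_P-s)<0$. Let $I'\subset I$ be the component of $\{\xi<0\}$ containing this time. By Cauchy–Schwarz it suffices to prove $\int_{I'}v^2\le C\sigma^{31/15}s$. The remaining time integrals are over $I'$.

For $\vartheta\in[0,1]$, use the displacement $\vartheta(\xi-s^{2/3})$, so that $\tilde X\le X$. Now $\langle\cdot\rangle$ is the mean over $\vartheta$. Let $\mu_\vartheta=\int d\,dt$ be the dissipation between the curves. Since $\int_0^1(\frac38-(1-\vartheta)^2)\,d\vartheta=\frac1{24}$, (5.3) and (5.4) give
$$
\int\big(v^2+\langle\tilde v^2\rangle\big)\le C\langle\mu_\vartheta\rangle+C\mathcal E(s). \tag{5.8}
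$$

To bound $\mu_\vartheta$, let $\mathsf V(t)$ be the state with coordinates $(\mathsf w(t),k)$. Write $\hat V$ for the corrected affine entropies, and consider the relative entropy
$$
\hat H-H(\mathsf V)-H'(\mathsf V)(\hat V-\mathsf V).
$$
Its production is at most $-cD+C|\dot{\mathsf w}||\hat V-\mathsf V|$. Its boundary term $\mathcal F$ on a curve is
$$
c_0(w-\mathsf w)^2+O\big((M+|e|)|V-\mathsf V|^2+(1+|e|)\sqrt D\big),
$$
where $c_0=\frac12(\lambda_2-\lambda_1)H''(r_1,r_1)>0$ is evaluated at $0$. Integrate between $\tilde X$ and $X$, use the bound on $\tilde e$ from Lemma 5.1, and average over $\vartheta$. The result is
$$
\langle\mu_\vartheta\rangle+\int\langle(\tilde w-\mathsf w)^2\rangle\le C\int(w-\mathsf w)^2+CM\mathcal B+C\mathcal E(s)+C\mathcal R, \tag{5.9}
$$
where
$$
\mathcal B=\int\big(v^2+\langle|\tilde V-\mathsf V|^2\rangle\big),\qquad\mathcal R=\int|\dot{\mathsf w}|\,(|\xi|+s^{2/3})\,\Big\langle|\tilde V-\mathsf V|+\sqrt{\tilde D}\Big\rangle.
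$$
The term $\mathcal R$ bounds the source because the curves $\tilde X$ sweep out the widest region as $\vartheta$ runs over $[0,1]$.

We have $\sup\xi^2\le2s\int v^2$ and $s^{1/3}\le\mathcal E(s)$. So (5.5) gives $\mathcal R\le CL^{-1}(\mathcal B+\mathcal E(s))$. Combining (5.8) and (5.9),
$$
\mathcal B\le C\int(w-\mathsf w)^2+C(M+L^{-1})\mathcal B+C\mathcal E(s),
$$
with $C$ independent of $L$. Fix $L$ large and take $M$ small. Then (5.7) gives $\mathcal B\le C\sigma^{31/15}s$. ∎

### 5.3. Selection of a point and a scale

The losses in Proposition 5.7 cannot simply be added, because the number of scales grows with $n_0$. We minimize over points and scales instead.

**Proposition 5.8 (Lower bound).** At time $n_0$, $w+z\ge-CM/\log(1/M)$.

*Proof.* For each $Q$, fix a pair of characteristics as in Proposition 4.4(b), and put $\bar m(Q,s)=\bar w(s)+\bar z(s)$. For scales $s\le\theta t_Q$, define
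$$
\mathcal J(Q,s)=\bar m(Q,s)+\varpi(s)-(s/t_Q)^{1/500},\qquad\varpi(s)=M(\log s)^{-40}.
$$
Choose $(P,s_0)$ minimizing $\mathcal J$ up to an error smaller than all the finitely many numbers $\frac12(\varpi(s)-\varpi(2s))$. We claim that
$$
2s_0>\theta t_P. \tag{5.10}
$$
Given (5.10), Lemma 5.4 yields $\inf\mathcal J\ge-3M^2-\varpi(s_*)$. For $t_Q=n_0$, Proposition 4.4(b) then gives
$$
(w+z)(Q)\ge\bar m(Q,s_*)-CM^{10/9}\ge-2\varpi(s_*)-CM^{10/9},
$$
which proves the proposition.

Suppose that (5.10) fails. Comparing $(P,s_0)$ with $(P,2s_0)$ gives
$$
\bar m(P,2s_0)-\bar m(P,s_0)\ge c\,\frac{\varpi(s_0)}{\log s_0}+c\Big(\frac{s_0}{t_P}\Big)^{1/500}. \tag{5.11}
$$
If $s_0\le M^{-400}$, this contradicts case (i) of Proposition 5.7, where flatness is automatic. So $s_0>M^{-400}$, and
$$
\sigma_0:=\varpi(s_0)+(s_0/t_P)^{1/500}\quad\text{satisfies}\quad s_0^{-1/300}\le\sigma_0\le M,\qquad s_0\sigma_0^{-500}\le t_P.
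$$

Use the cone of $P$, with the state $K=(\bar w_{X'}(s_0),\bar z_X(s_0))$. For $Q\in\Omega_{t_P/2}$, compare $(P,s_0)$ with $(Q,s_0')$. Since $\varpi(s_0')\le C\varpi(s_0)$, Lemma 5.2 gives
$$
(w+z)(Q)\ge(w+z)(K)-C\sigma_0-\tfrac12s_0^{1/6}\sqrt{D(Q)}. \tag{5.12}
$$

Let $\sigma(r)\le C_0M$ be the least $\sigma\ge0$ for which $\Omega_r$ is $(\sigma,s_0)$-flat. Let $A\ge\sigma_0$ be the least number such that
$$
\sigma(r)\le\alpha(r):=A\,(r/s_0)^{1/400}\qquad\text{for }s_0\le r\le t_P/2.
$$
Consider a scale $s\ge s_0$ with $\alpha(s)\le1$ and $s/\sigma_0\le t_P/2$. Put $\sigma=\min(\alpha(s)^{399/400},C_0M)$. Then $\sigma(s/\sigma)\le\sigma$, so Proposition 5.7 gives
$$
\bar z_X(2s)-\bar z_X(s)\le C\alpha(s)^{1.03},\qquad\bar w_{X'}(2s)-\bar w_{X'}(s)\le C\alpha(s)^{1.03}. \tag{5.13}
$$

We show that $A\le C\sigma_0$. If $A>\sigma_0$, choose $r$ with $\sigma(r)\ge\alpha(r)/2$, and write $\alpha=\alpha(r)\le2C_0M$. Then $r\le s_0\sigma_0^{-400}$. Take a scale $S\in[r\alpha^{-2},2r\alpha^{-2}]$. It satisfies $4S/\sigma_0\le t_P/2$ and $\alpha(4S)\le C\alpha^{0.995}$. Summing the geometric series (5.13) from $s_0$ to $S$ gives
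$$
\bar z_X(S)\le z(K)+C\alpha^{1.02}.
$$
Lemma 5.6, with $\sigma=\alpha(4S)$ and $s=s_0$, shows that in $\Omega_r$
$$
z-z(K)\le C(\alpha^{1.02}+\sigma_0)+\tfrac14s_0^{1/6}\sqrt D.
$$
The same upper bound holds for $w-w(K)$. Together with (5.12), each upper bound gives a lower bound on the other invariant. Thus
$$
\alpha/2\le\sigma(r)\le C(\alpha^{1.02}+\sigma_0).
$$
Since $\alpha=O(M)$, we get $A\le\alpha\le C\sigma_0$.

Now (5.13) at $s=s_0$ bounds the left-hand side of (5.11) by $C\sigma_0^{1.03}$. But $\varpi(s_0)^{0.03}\le M^{0.03}/\log s_0$ and $(s_0/t_P)^{1/500}\le M^2$. This contradicts (5.11) for small $M$, and (5.10) follows. ∎

## 6. Convergence

### 6.1. Uniform stability

**Theorem 6.1 (Uniform $L^\infty$ bound).** Assume (1.2), and let the scheme (2.1) be dissipative. For every $M>0$ there is $\delta>0$ with the following property. If $\|U^\circ-\bar U\|_{L^\infty}\le\delta$, then the numerical solution is defined for all times, and
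$$
|f_j^n-f^{\rm eq}(\bar U)|\le M\qquad\text{for all }n\in\mathbb N,\ j\in\mathbb Z,\ \Delta x>0.
$$

*Proof.* We may take $M$ small. The bound holds for $n\le2T_0$ by the choice of $\delta$. Assume (3.2). Propositions 4.4 and 5.8 give $|V|\le CM/\log(1/M)$ at time $n_0$. By Proposition 3.3,
$$
|f^{n_0}|\le CM/\log(1/M)+CM^2\le M.
$$
None of the choices of $M$, $T_0$ and $\delta$ depends on $n_0$, so the induction closes. In lattice units, $\Delta x$ enters only through the initial cell averages, which are bounded by $\delta$. ∎

### 6.2. Convergence to a weak entropy solution

We use two classical results.

- *Murat's lemma* [20]. Suppose a sequence is bounded in $W^{-1,\infty}_{\rm loc}$ and is the sum of a sequence precompact in $H^{-1}_{\rm loc}$ and one bounded in $L^1_{\rm loc}$. Then it is precompact in $H^{-1}_{\rm loc}$.
- *DiPerna's theorem* [12], see also [9]. Consider a smooth, strictly hyperbolic, genuinely non-linear $2\times2$ system and a sequence of functions with values in a small neighbourhood of a state. If the production of every smooth entropy is precompact in $H^{-1}_{\rm loc}$, then a subsequence converges almost everywhere.

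Let $f_\Delta$ be the piecewise constant numerical solution in the physical variables, and let $U_\Delta=\mathsf Pf_\Delta$.

**Theorem 6.2 (Convergence).** Under the assumptions of Theorem 6.1, let $H$ be a smooth entropy with $H''(\bar U)>0$. There is $\delta>0$ such that the following holds whenever $\|U^\circ-\bar U\|_{L^\infty}\le\delta$.

On bounded sets, $\|f_\Delta-f^{\rm eq}(U_\Delta)\|_{L^2}=O(\sqrt{\Delta x})$. Every sequence $\Delta x\to0$ has a subsequence along which
$$
U_\Delta\to U,\qquad f_\Delta\to f^{\rm eq}(U)\qquad\text{in }L^p_{\rm loc}([0,\infty)\times\mathbb R)\text{ for all }p<\infty.
$$
The limit $U$ is a bounded weak solution of (1.1). For every non-negative $\chi\in C_c^1([0,\infty)\times\mathbb R)$, it satisfies
$$
\iint\big(H(U)\chi_t+\lambda\psi_H(U)\chi_x\big)\,dx\,dt+\int H(U^\circ)\chi(0,x)\,dx\ge0.
$$

*Proof.* By Theorem 6.1, Section 3 applies with $n_0=\infty$. Return to physical variables. The initial layer $t\le t_0\Delta t$ has width $O(\Delta x)$. Outside it, (3.7) gives $\iint D=O(\Delta x)$ on bounded sets. Proposition 3.3 then proves the first claim, and shows that $U_\Delta-V\to0$ in $L^2_{\rm loc}$.

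For every smooth entropy, Proposition 3.4 becomes
$$
\partial_t\eta(V)+\lambda\partial_x\psi_\eta(V)=\operatorname{div}_{t,x}O(\sqrt D)-m_\eta/\Delta t.
$$
The first term on the right tends to $0$ in $H^{-1}_{\rm loc}$, and the second is bounded in $L^1_{\rm loc}$. Murat's lemma and DiPerna's theorem give the convergent subsequence.

For fixed $n$, $f_j^n$ is a Lipschitz function of finitely many neighbouring initial averages, and it equals the equilibrium when these coincide. Hence $f^n\to f^{\rm eq}(U^\circ)$ in $L^1_{\rm loc}(\mathbb R)$. By dominated convergence, $V\to U^\circ$ and $D\to0$ in $L^1_{\rm loc}(\mathbb R)$ at time $t_0\Delta t$.

Test the corrected balances on $t\ge t_0\Delta t$ and pass to the limit. Affine entropies have $m_\eta=0$, which gives the weak formulation with its initial datum. The inequality $m_H\ge0$ gives the entropy condition. ∎

## 7. Conclusions and perspectives

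For $2\times2$ systems satisfying (1.2), a *linear* test at one state implies *non-linear* stability in $L^\infty$ and convergence through shocks. The test allows negative coefficients in the relaxation, general equilibria and multiple relaxation times.

The result has definite limits.

- The threshold $\delta$ depends on the scheme, in particular on the relaxation parameters, and the proof gives no useful numerical value for it.
- The entropy inequality is obtained for a uniformly convex entropy chosen in advance.
- We do not prove uniqueness of the limit. For data of small variation, the weak–BV principle of [8] and the trace theorem of [23] suggest a route.
- Definition 2.1(b) excludes schemes with an undamped checkerboard mode, such as the three-population scheme that conserves mass and momentum.

Removing the last restriction, and treating large data or the full Euler system, are natural next problems.

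## References

1. D. Aregba-Driollet, *Convergence of lattice Boltzmann methods with overrelaxation for a nonlinear conservation law*, ESAIM Math. Model. Numer. Anal. 58 (2024).
2. D. Aregba-Driollet and T. Bellotti, *Monotonicity and convergence of two-relaxation-times lattice Boltzmann schemes for a non-linear conservation law*, SIAM J. Numer. Anal. 64 (2026); arXiv:2501.07934.
3. P. Baiti, A. Bressan and H. K. Jenssen, *An instability of the Godunov scheme*, Comm. Pure Appl. Math. 59 (2006).
4. M. K. Banda, W.-A. Yong and A. Klar, *A stability notion for lattice Boltzmann equations*, SIAM J. Sci. Comput. 27 (2006).
5. T. Bellotti, P. Helluy and L. Navoret, *Fourth-order entropy-stable lattice Boltzmann schemes for hyperbolic systems*, SIAM J. Sci. Comput. 47 (2025).
6. S. Bianchini, R. M. Colombo and F. Monti, *$2\times2$ systems of conservation laws with $L^\infty$ data*, J. Differential Equations 249 (2010).
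7. F. Caetano, F. Dubois and B. Graille, *A result of convergence for a mono-dimensional two-velocities lattice Boltzmann scheme*, Discrete Contin. Dyn. Syst. Ser. S 17 (2024).
8. G. Chen, S. G. Krupa and A. F. Vasseur, *Uniqueness and weak-BV stability for $2\times2$ conservation laws*, Arch. Ration. Mech. Anal. 246 (2022).
9. C. M. Dafermos, *Hyperbolic Conservation Laws in Continuum Physics*, 4th ed., Springer, 2016.
10. C. De Lellis, F. Otto and M. Westdickenberg, *Minimal entropy conditions for Burgers equation*, Quart. Appl. Math. 62 (2004).
11. X. Ding, G.-Q. Chen and P. Luo, *Convergence of the Lax–Friedrichs scheme for isentropic gas dynamics I, II*, Acta Math. Sci. 5 (1985).
12. R. J. DiPerna, *Convergence of approximate solutions to conservation laws*, Arch. Ration. Mech. Anal. 82 (1983).
13. L. C. Evans, *Adjoint and compensated compactness methods for Hamilton–Jacobi PDE*, Arch. Ration. Mech. Anal. 197 (2010).
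14. J. Glimm and P. D. Lax, *Decay of solutions of systems of nonlinear hyperbolic conservation laws*, Mem. Amer. Math. Soc. 101 (1970).
15. B. Graille, *Approximation of mono-dimensional hyperbolic systems: a lattice Boltzmann scheme as a relaxation method*, J. Comput. Phys. 266 (2014).
16. K. Guillon, R. Hélie and P. Helluy, *Stability analysis of the vectorial lattice-Boltzmann method*, arXiv:2402.09813.
17. C. Lattanzio and D. Serre, *Convergence of a relaxation scheme for hyperbolic systems of conservation laws*, Numer. Math. 88 (2001).
18. A. Majda and R. L. Pego, *Stable viscosity matrices for systems of conservation laws*, J. Differential Equations 56 (1985).
19. H. P. McKean, *Speed of approach to equilibrium for Kac's caricature of a Maxwellian gas*, Arch. Ration. Mech. Anal. 21 (1966).
20. F. Murat, *L'injection du cône positif de $H^{-1}$ dans $W^{-1,q}$ est compacte pour tout $q<2$*, J. Math. Pures Appl. 60 (1981).
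21. Y. Shizuta and S. Kawashima, *Systems of equations of hyperbolic-parabolic type with applications to the discrete Boltzmann equation*, Hokkaido Math. J. 14 (1985).
22. J. A. Smoller and J. L. Johnson, *Global solutions for an extended class of hyperbolic systems of conservation laws*, Arch. Ration. Mech. Anal. 32 (1969).
23. L. Talamini, *Strong traces for solutions of $2\times2$ nonlinear hyperbolic systems*, arXiv:2606.23497.
24. V. Thomée, *Stability of difference schemes in the maximum-norm*, J. Differential Equations 1 (1965).
25. G. Wissocq, Y. Liu and R. Abgrall, *A positive- and bound-preserving vectorial lattice Boltzmann method in two dimensions*, arXiv:2411.15001.
26. Y. Zhang, P. Lin, J. Zhao and W. Zhao, *A lattice Boltzmann method with adaptive relaxation parameter and Lax–Friedrichs-type equilibrium for hyperbolic systems*, arXiv:2609.18177.
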